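\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=2.3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk}{\textbf{Remark}}
\numberwithin{equation}{section}
\numberwithin{thm}{section}
\allowdisplaybreaks

\newcommand\E{\mathbb E}
\newcommand\M{\mathbb M}
\newcommand\R{\mathbb R}
\newcommand\D{\mathbb D}
\newcommand\JJ{\mathcal J}
\newcommand\BB{\mathcal B}
\newcommand\FF{\mathcal F}
\newcommand\ve{\varepsilon}
\newcommand\Vol{\mathrm{Vol}}
\newcommand\Var{\mathrm{Var}}
\newcommand\tr{\operatorname{tr}}
\newcommand\HS{\mathrm{HS}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\title[Equidistribution of eigenfunctions on small balls]{Equidistribution of eigenfunctions on small balls for almost every metric in high dimensions}
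\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study individual Laplacian eigenfunctions at small scales when the metric is chosen at random in a conformal class. Fix a finite degree of smoothness and let the dimension be sufficiently large. We prove that, on every compact manifold and for almost every metric, all eigenfunctions equidistribute uniformly on all balls of radius at least $\lambda^{-1+\ve}$ and are bounded by $O(\lambda^\ve)$. Both exponents are optimal. On each such ball, every moment agrees asymptotically with that of a random wave. No assumption is made on the geodesic flow, and there is no exceptional subsequence.
\end{abstract}

\maketitle

\section{Introduction}
Random waves were proposed by Berry \cite{B} as a model for the eigenfunctions of chaotic systems. In $\R^n$, the model is the centred Gaussian field $\mathsf u$ with covariance
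$$\E\big(\mathsf u(y)\mathsf u(y')\big)=\JJ(|y-y'|),\qquad\JJ(r)=\frac1{|\mathbb S^{n-1}|}\int_{\mathbb S^{n-1}}e^{ir\xi_1}\,d\xi.$$
On a compact manifold $\M$, one takes random sums of the eigenfunctions in a spectral window near the frequency $\lambda$. Han-Tacy \cite{HT} showed that such sums equidistribute on a given ball at every scale above the Planck scale $\lambda^{-1}$, and uniformly over all balls at scales approaching $\lambda^{-1/2}$. De Courcy-Ireland \cite{CI} brought the uniform statement to within a power of $\log\lambda$ of the Planck scale.

The question behind these results is whether true eigenfunctions behave in the same way. Let $u$ be real-valued, with
\begin{equation}\label{eq:eig}
\Delta_gu=\lambda^2u\quad\text{and}\quad\frac1{\Vol(\M)}\int_\M|u|^2\,d\Vol=1.
\end{equation}
The model predicts that, for every $\ve>0$,
\begin{equation}\label{eq:predict}
\|u\|_{L^\infty}=O(\lambda^\ve)\quad\text{and}\quad\sup_{x\in\M,\ r\ge\lambda^{-1+\ve}}\left|\frac1{\Vol(B(x,r))}\int_{B(x,r)}|u|^2\,d\Vol-1\right|\to0.
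\end{equation}

Much less is known. If the geodesic flow is ergodic, a full density sequence of eigenfunctions equidistributes at fixed scales, by Snirelman \cite{Sn}, Zelditch \cite{Z} and Colin de Verdi\`ere \cite{CdV}. In negative curvature, Han \cite{Ha} and Hezari-Rivi\`ere \cite{HR} reached logarithmic scales along such a sequence. Polynomial scales are known in arithmetic settings, see Luo-Sarnak \cite{LS} and Lester-Rudnick \cite{LR}. Equidistribution of the whole sequence, even at fixed scales, is the quantum unique ergodicity conjecture of Rudnick-Sarnak \cite{RS}. Lindenstrauss \cite{Li} proved it for Hecke eigenfunctions on compact arithmetic surfaces. The general bound $\|u\|_{L^\infty}=O(\lambda^{(n-1)/2})$ has a logarithmic improvement in negative curvature, by B\'erard \cite{Be}, and a power improvement for Hecke eigenfunctions, by Iwaniec-Sarnak \cite{IS}.

Another approach is to randomise the operator. Chatterjee-Galkowski \cite{CG} obtained quantum unique ergodicity for nonlocal random perturbations of the Laplacian. Ingremeau-Vogel \cite{IV1, IV2} obtained Gaussian limits for propagated Lagrangian states, and improved $L^\infty$ bounds, under random perturbations that depend on the frequency. See also Moy \cite{Mo} for spectral statistics in that model.

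Here we randomise the metric once and prove \eqref{eq:predict} for all the eigenfunctions of its Laplace-Beltrami operator. Let $(\M,g_0)$ be a smooth, compact, connected Riemannian manifold of dimension $n$ without boundary. Let $\{e_j\}$ be a real orthonormal eigenbasis of its (positive) Laplacian, with eigenvalues $\lambda_j^2$. We use the Gaussian measures on a conformal class that were considered by Canzani-Jakobson-Wigman \cite{CJW}.

\begin{defn}[Random metrics]\label{def:metric}
Let $k\ge10$ be an integer and $\sigma=k+n/2$. With independent standard Gaussian variables $a_j$, set
$$g=e^{2\phi}g_0,\qquad\phi=\sum_ja_j(1+\lambda_j^2)^{-\sigma/2}e_j.$$
Then $\phi\in C^{k-1}(\M)$ almost surely, and the law of $\phi$ has full support in $C^{k-1}(\M)$.
\end{defn}

In the statements below, balls and volumes refer to $g$. Our first theorem concerns the size of eigenfunctions.

\begin{thm}[Sup norms]\label{thm:sup}
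Suppose that $n\ge10^4k^2$. Almost surely, for every $\ve>0$, all solutions of \eqref{eq:eig} with $\lambda$ sufficiently large satisfy $\|u\|_{L^\infty(\M)}\le\lambda^\ve$.
\end{thm}

Our main theorem is the second half of \eqref{eq:predict}, with a power rate.

\begin{thm}[Uniform equidistribution of eigenfunctions at small scales]\label{thm:sse}
Suppose that $n\ge10^4k^2$. For every $\ve>0$ there is $c>0$ such that, almost surely, all solutions of \eqref{eq:eig} with $\lambda$ sufficiently large satisfy
$$\left|\frac1{\Vol(B(x,r))}\int_{B(x,r)}|u|^2\,d\Vol-1\right|\le\lambda^{-c}\quad\text{for all }x\in\M\text{ and }r\ge\lambda^{-1+\ve}.$$
\end{thm}

In fact, an eigenfunction resembles a random wave on each of these balls. Fix a measurable $g_0$-orthonormal frame field. Multiplied by $e^{-\phi}$, it identifies each $(T_x\M,g)$ with $\R^n$. We write
$$u_x(y)=u\big(\exp_x(y/\lambda)\big)\quad\text{for }y\in\R^n.$$

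\begin{thm}[Moments on small balls]\label{thm:mom}
Suppose that $n\ge10^4k^2$. For every $\ve>0$ and $m\ge1$ there is $c>0$ such that, almost surely, all solutions of \eqref{eq:eig} with $\lambda$ sufficiently large satisfy
$$\left|\frac1{\Vol(B)}\int_Bu_x(y_1)\cdots u_x(y_m)\,d\Vol(x)-\E\big(\mathsf u(y_1)\cdots\mathsf u(y_m)\big)\right|\le\lambda^{-c}$$
for all balls $B$ of radius at least $\lambda^{-1+\ve}$ and all $|y_1|,\dots,|y_m|\le\ve^{-1}$.
\end{thm}

Theorem \ref{thm:sse} is the case $m=2$ and $y_1=y_2=0$.

\begin{cor}\label{cor}
Suppose that $n\ge10^4k^2$. Almost surely, the following statements hold for every sequence of solutions of \eqref{eq:eig} with $\lambda\to\infty$.
\begin{enumerate}[(i).]
\item If $x$ is uniformly distributed in any ball of radius at least $\lambda^{-1+\ve}$, then $u_x$ converges in law to $\mathsf u$, locally uniformly in $\R^n$.
\item For every $0<p<\infty$, the mean of $|u|^p$ over any such ball tends to $\E|\mathsf u(0)|^p$.
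\item The only semiclassical measure is the Liouville measure. That is, $\Delta_g$ is quantum uniquely ergodic.
\end{enumerate}
\end{cor}

At fixed scales, (i) is Berry's conjecture in the form given by Abert-Bergeron-Le Masson \cite{ABL} and Ingremeau \cite{In}.

\begin{rmk}\hfill
\begin{enumerate}[(1).]
\item One cannot take $\ve=0$ in \eqref{eq:predict}. By Corollary \ref{cor}, the sup norms tend to infinity and equidistribution fails at the scale $r=C/\lambda$.
\item The geodesic flow plays no role. The conclusions hold for a $C^{k-1}$-dense set of metrics on $\M$. This includes negatively curved metrics when $\M$ has any, and also metrics arbitrarily close to a round or a flat one.
\item The theorems do not cover $C^\infty$ metrics or low dimensions. Our method needs the part of the metric at the Planck scale to mix many eigenvalues. Its scattering rate is about $\lambda^{1-2k}$ and the mean spacing of the eigenfrequencies is about $\lambda^{1-n}$, so the method needs at least $n>2k$. We have not optimised the condition $n\ge10^4k^2$.
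\end{enumerate}
\end{rmk}

The proof has three parts. In Section \ref{sec:initial}, we use the metric at an intermediate scale to give independent phases to the pieces of an outgoing wave. This determines the resolvent in a polynomially thin spectral window. In Section \ref{sec:flow}, we add the Planck scale part of the metric as a Brownian motion, and shrink the window until it contains only $\lambda^\ve$ eigenvalues. In Section \ref{sec:uniform}, we show that in the last part of this evolution all the functions in the window acquire Gaussian moments.

Following a resolvent along a characteristic is a method from random matrix theory, see von Soosten-Warzel \cite{vSW}. The quadratic evolution of the squared resolvent is central to the work of Yau-Yin \cite{YY} on band matrices, and Cipolloni-Erd\H os-Henheik \cite{CEH} used characteristics to prove equidistribution of eigenvectors. For a scalar random potential, Black-Drogin-Hern\'andez \cite{BDH} used $L^p\to L^q$ bounds to control the resolvent. We borrow from all of these.

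Throughout, $A\lesssim B$ means $A\le CB$ with $C$ independent of the small parameter $h$. An event holds \emph{with overwhelming probability} if its complement has probability $O(h^\infty)$. We write $A\prec B$ if, for every $\ve>0$, $|A|\le h^{-\ve}B$ with overwhelming probability. We put $\langle r\rangle=1+|r|$.

\section{Preliminaries}\label{sec:pre}
We fix a small $h>0$ and consider the eigenfunctions with
\begin{equation}\label{eq:window}
|h^2\lambda^2-1|\le h^{n+1}.
\end{equation}
In \S\ref{sec:dec}, we split the metric into independent pieces adapted to $h$. In \S\ref{sec:spec}, we pass to a Schr\"odinger operator and recall the kernel estimates we need. In \S\ref{sec:prob}, we give two concentration inequalities. The following parameters are used throughout:
$$\theta=h^{\frac1{100k}},\qquad L=h^{-1+\frac1{2k}},\qquad\alpha=h^{1-\frac1k},\qquad\ell=h^{\frac1{100n}},\qquad s=h^{2k+1},\qquad\nu=\frac{n-2}2.$$

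\subsection{Decomposition of the metric}\label{sec:dec}
Suppose that $V$ is a contraction from a Hilbert space into the Cameron-Martin space of a centred Gaussian field. Then the field is, in law, the sum of $V$ applied to white noise and an independent centred Gaussian field with smaller covariance. We use this fact twice.

Let $v_j=(1+\lambda_j^2)^{-\sigma}$ and $v_*=(1+\theta^2h^{-2})^{-\sigma}$. Write $\phi=\phi_{\rm low}+\phi_{\rm high}$, where the two fields are independent and their coefficients have variances $(v_j-v_*)_+$ and $\min(v_j,v_*)$.

Choose a maximal $hL$-separated set $\{x_p\}$ in $(\M,g_0)$ and a partition of $\M$ into cells $C_p\subset B_{g_0}(x_p,hL)$. Let $b_p=b(d_{g_0}(\cdot,x_p)/hL)$, where $b(r)=\exp(-1/(9-r^2))$ for $r<3$ and $b(r)=0$ otherwise. The supports have bounded overlap, so
$$\Big\|\alpha\sum_pc_pb_p\Big\|_{H^\sigma(g_0)}\lesssim\alpha(hL)^{-k}|c|=o(|c|).$$
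Projecting $b_p$ to the frequencies $\lambda_j\le\theta/2h$ changes it by $O(h^\infty)$, and at these frequencies $v_j-v_*\ge v_j/2$. Hence,
$$\phi_{\rm low}=\phi_1+\zeta+O(h^\infty),\qquad\zeta=\alpha\sum_p\omega_pb_p.$$
Here, the $\omega_p$ are independent standard Gaussian variables, and $\phi_1$ is independent of them and has frequencies at most $\theta/h$.

By the pointwise Weyl law, the derivatives of $\phi_{\rm high}$ of order $j\le3$ have standard deviation $O((\theta/h)^{j-k})$. So $\|\phi-\phi_1\|_{C^2(g_0)}\le1$ with overwhelming probability. From now on we condition on $\phi_1$ and assume that $\|\phi_1\|_{C^2(g_0)}\le A_0$. Constants may depend on $A_0$. We also condition on the event that all $|\omega_p|\le\log(1/h)$. It has overwhelming probability and preserves independence.

Unless stated otherwise, $\Delta$, $\nabla$, the distance $d$, and all norms and integrals now refer to
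$$g_1=h^{-2}e^{2\phi_1}g_0.$$
In this metric the wavelength is of order one and the total volume is $N\approx h^{-n}$. Balls of radius $r\lesssim h^{-1}$ have volume comparable to $r^n$, the curvature is $O(h^2)$, and the first nonzero eigenvalue is $\gtrsim h^2$. By the \emph{chart at $x$} we mean $g_0$-normal coordinates, dilated so that $g_1^{ij}(0)=\delta^{ij}$. Bernstein's inequality for $\phi_1$ gives
\begin{equation}\label{eq:coef}
|\partial^\gamma g_1^{ij}|\le C_\gamma h\theta^{|\gamma|-1}\quad\text{for }|\gamma|\ge1.
\end{equation}
Thus $g_1$ and $\theta^2g_1$ have uniformly bounded geometry, and the Cameron-Martin norm of $\phi_{\rm high}$ is comparable to
\begin{equation}\label{eq:CM}
v\mapsto h^{-k}\big\|(\theta^2+\Delta)^{\sigma/2}v\big\|_2.
\end{equation}

Fix an even function $\chi_0$ with $\chi_0(0)=1$ and $0\le\widehat\chi_0\in C_c^\infty(-1,1)$. Put
$$U=\chi_0(\ell\sqrt\Delta),\qquad S=U^2,\qquad\mathcal N=(2+\nu\Delta)^{-1}U.$$
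Since $\sqrt s\,\|\mathcal N\|_{L^2\to H^\sigma}\lesssim\sqrt s\,\ell^{-\sigma}=o(h^k)$, we may write $\phi_{\rm high}=\rho-\mathcal N\BB_s$. Here, $\BB_t$ is a cylindrical Brownian motion on $L^2(\M)$, and $\omega$, $\rho$, $\BB$ are independent. Set
$$\varphi_t=\zeta+\rho-\mathcal N\BB_t\quad\text{for }0\le t\le s.$$
The fields $\rho$ and $\mathcal N\BB_t$ have smaller covariance than $\phi_{\rm high}$. So, with overwhelming probability,
\begin{equation}\label{eq:sizes}
\phi-\phi_1=\varphi_s+O_{C^2}(h^\infty),\qquad\|\rho\|_{C^2}\le h^{k-\frac1{10}},\qquad\sup_{t\le s}\|\varphi_t\|_{C^2}\le h^{\frac45}.
\end{equation}

\subsection{Spectral estimates}\label{sec:spec}
We identify operators with their kernels. We write $A_x=A(\cdot,x)$, and $A\circ B$ for the pointwise product of two kernels. The Schur norm $\|A\|_{\rm S}$ is the supremum of the $L^1$ norms of the rows and columns of $A$, or the sup norm if $A$ is a multiplication operator. It dominates the operator norm on every $L^p$. We write $O_{\rm S}$ for errors in this norm.

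Fix $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[0,3/2]$. Put
$$J=\chi(\Delta),\qquad R_0=(1-J)(\Delta-1)^{-1}.$$
Let $\widetilde J$ be a wider cutoff of the same kind, so that $\widetilde JJ=J$.

A direct computation shows that $\Delta_{e^{2\varphi}g_1}u=u$ if and only if $w=e^{\nu\varphi}u$ solves
\begin{equation}\label{eq:conf}
(\Delta+W(\varphi)-1)w=0,\quad\text{where }W(\varphi)=\nu^2\nabla\varphi\cdot\nabla\varphi-\nu\Delta\varphi+1-e^{2\varphi}.
\end{equation}
We put $P=\Delta+W(\zeta)-1$. Note that $\nabla^jW(\zeta)=O(\alpha L^{-j}\log(1/h))$ for $j\le1$, and that the derivatives of $W(\zeta)$ obey the bounds in \eqref{eq:coef}.

\begin{lemma}[Kernel estimates]\label{lem:kernels}\hfill
\begin{enumerate}[(i).]
\item The kernels of $J$ and $\widetilde J$, and all their derivatives, are $O(\langle d\rangle^{-\infty})$.
\item The kernels of $R_0$, $(2+\nu\Delta)^{-1}$ and $\nabla(2+\nu\Delta)^{-1}$ are $O(d^{1-n}\langle d\rangle^{-\infty})$.
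\item The kernels of $U$ and $S$ are $O(\ell^{-n})$ and vanish for $d>2\ell$. Moreover, $U1=1$, $\|U\|\le1$ and $\|(1-U)v\|_2\lesssim\ell\|\nabla v\|_2$.
\item In the chart at $x$, for $|y|\le\theta^{-3}$, the function $J_y$ differs from its Euclidean counterpart by $O(h\langle y\rangle)$ in $L^2$.
\item For $v$ supported in the chart, let $v^\flat=\chi(|D|^2/4)v$, where $D=-i\partial$. Then $J_x^\flat=J_x+O(h^\infty)$, and $a(P)(v-v^\flat)=O(h^\infty)\|v\|_2$ for $a\in C_c^\infty(-1/2,1/2)$.
\end{enumerate}
\end{lemma}

These facts are standard. Parts (i)--(iii) follow from finite propagation speed and bounded geometry, see Cheeger-Gromov-Taylor \cite{CGT}. Part (iv) follows from \eqref{eq:coef} and Duhamel's formula for the wave equation. Part (v) is the semiclassical functional calculus with parameter $\theta$, see Zworski \cite[Chapter 14]{Zw}. Here and below we omit spatial cutoffs that change a function by $O(h^\infty)$.

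The Euclidean kernel that we aim for is
$$E(r)=i\int_0^\infty E_t(r)\,dt,\qquad E_t(r)=\frac1{(2\pi)^n}\int_{\R^n}\chi(|\xi|^2)^2e^{-it(|\xi|^2-1)+ir\xi_1}\,d\xi.$$
It is smooth and even. By stationary phase, $|E_t|\lesssim t^{-n/2}$ and $|E(r)|\lesssim\langle r\rangle^{-(n-1)/2}$. Also, $\Im E=\mu\JJ$ for a constant $\mu=\mu(n)>0$.

We now define the operators that we follow in time. Let
$$q(x)=\nu^2\|\nabla_x\mathcal N(x,\cdot)\|_2^2-2\|\mathcal N(x,\cdot)\|_2^2,\qquad\Sigma=q-\Re E(0)-S\circ\big(R_0(1+J)\big).$$
The operator $\Sigma$ is real and symmetric, its kernel vanishes for $d>1$, and $\|\Sigma\|_{\rm S}\le h^{-1/10}$. It will cancel an It\^o correction. Set
$$H_t=\Delta+W(\varphi_t)+(s-t)\Sigma,$$
and for $z\notin\R$,
$$G=G_t^z=(H_t-z)^{-1},\qquad\Psi=GJ,\qquad K=JGJ,\qquad\Lambda=\sup_{x,y}|K(x,y)-E(d(x,y))|.$$
The kernels of $G$ and $K$ are symmetric, and $K^{\bar z}=\overline{K^z}$. The resolvent identity gives
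\begin{equation}\label{eq:Ward}
(\Psi^z)^T\Psi^{z'}=\frac{K^z-K^{z'}}{z-z'},\qquad\Psi^*\Psi=\frac{\Im K}{\Im z}.
\end{equation}

\subsection{Probabilistic estimates}\label{sec:prob}
All our kernels are Lipschitz in $x$, $y$ and $z$ with constant $h^{-C}$. By a union bound over a net, estimates that hold with overwhelming probability for fixed parameters therefore hold uniformly. We use this without further comment.

\begin{lemma}\label{lem:mart}
Let $\mathcal M_t=\sum_i\int_0^tA_i\,dB_i$, where the $B_i$ are independent Brownian motions and the $A_i$ are adapted matrices of size at most $h^{-C}$. Suppose that $\kappa$ is deterministic and
$$\int\Big(\Big\|\sum_iA_i^*A_i\Big\|+\Big\|\sum_iA_iA_i^*\Big\|\Big)\,dt\prec\kappa^2.$$
Then $\sup_t\|\mathcal M_t\|\prec\kappa$.
\end{lemma}
\begin{proof}
Doubling the size, we may assume that the $A_i$ are Hermitian. By It\^o's formula,
$$\exp\Big(-\frac1{2\kappa^2}\int_0^t\Big\|\sum_iA_i^2\Big\|\Big)\tr\cosh(\mathcal M_t/\kappa)$$
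is a supermartingale. The maximal inequality finishes the proof.
\end{proof}

The next lemma is a variant of the exchangeable pairs argument of Chatterjee \cite{Ch}. Let $\E_p$ denote integration in $\omega_p$. A superscript $(p)$ means that $\omega_p$ is replaced by an independent copy.

\begin{lemma}\label{lem:pairs}
Let $\Xi=\sum_pY_p$, where $|Y_p(\omega,\rho)|\le h^{-C}$. Suppose that $\E_pY_p=O(h^\infty)$ for all $p$ outside a fixed set of bounded cardinality, and that
$$\sum_p\big(|Y_p|^2+|Y_p^{(p)}|^2\big)\prec\kappa_1^2,\qquad\sum_p|\Xi-\Xi^{(p)}|^2\prec\kappa_2^2,$$
where $h^C\le\kappa_1\le\kappa_2$ are deterministic. Then $|\Xi|^2\prec\kappa_1\kappa_2$.
\end{lemma}
\begin{proof}
Let $a(\Xi)=|\Xi|^{2m-2}\overline\Xi$, so that $\E|\Xi|^{2m}=\sum_p\E(Y_pa(\Xi))$. For $p$ outside the fixed set, we may subtract $\E(Y_pa(\Xi^{(p)}))=O(h^\infty)$. We have
$$|a(\Xi)-a(\Xi^{(p)})|\le C_m|\Xi-\Xi^{(p)}|\big(|\Xi|^{2m-2}+|\Xi^{(p)}|^{2m-2}\big).$$
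In the term containing $|\Xi^{(p)}|^{2m-2}$, we exchange $\omega_p$ and its copy. The Cauchy-Schwarz inequality in $p$ then gives
$$\E|\Xi|^{2m}\le h^{-\ve}\big(\kappa_1\kappa_2\,\E|\Xi|^{2m-2}+\kappa_1\E|\Xi|^{2m-1}\big)+O(h^\infty).$$
As $m$ and $\ve$ are arbitrary, the lemma follows from the H\"older and Markov inequalities.
\end{proof}

\section{The resolvent in a polynomial window}\label{sec:initial}
In this section, we determine the resolvent at time $t=0$.

\begin{prop}\label{prop:initial}
Fix $c,C>0$. With overwhelming probability, $\Lambda\le h^{1/2}$ at $t=0$ for all $z$ with $|z-1|\le Cs$ and $\Im z\ge cs$.
\end{prop}

We first show that a wave which is spread out in frequency becomes spread out in space. In the chart at $x$, let
$$\mathsf m(v)=\sup_\xi\|\widehat v\|_{L^2(B(\xi,\theta))}.$$

\begin{lemma}\label{lem:prop}
Let $\theta^{-2}\le T\le2L\theta^{-2}$. Suppose that $v$ is supported in $|y|\lesssim\theta T$ and $\|v\|_2\le h^{-C}$. Then the following statements hold up to errors $O(h^\infty)$.
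\begin{enumerate}[(i).]
\item For $0\le t\le T$, the function $e^{-itP}v^\flat$ is supported in $|y|\le9T$, and $\mathsf m(e^{-itP}v^\flat)\prec\mathsf m(v^\flat)$.
\item For every ball $B$ of radius $O(\theta T)$, we have $\|e^{-iTP}v^\flat\|_{L^2(B)}\prec\mathsf m(v^\flat)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Modify the metric and the potential outside $|y|\le10T$ so that they are Euclidean and zero for $|y|\ge20T$. Since $hT\le\theta$, we obtain an operator $P=|D|^2-1+\mathcal Q$ on $\R^n$, in which $\mathcal Q$ has order two and coefficients $O(\theta)$, with derivatives bounded as in \eqref{eq:coef}. By ellipticity, $e^{-itP}$ is uniformly bounded on every Sobolev space $H^j$.

Use a smooth partition of unity at scale $\theta$ in frequency to write $v^\flat=\sum_\xi v_\xi$, where $\xi\in\theta\mathbb Z^n$, $|\xi|\le4$ and $\|v_\xi\|_2\lesssim\mathsf m(v^\flat)$. For fixed $\xi$, put
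$$Y=\frac{y-2t\xi}{\theta T},\qquad Z=\frac{D-\xi}\theta.$$
We have $[\partial_t+i|D|^2,Y]=2Z/T$, $[Y,Z]=O(1)$ and $h/\theta\le1/T$. Hence $[\partial_t+iP,Y^\gamma Z^{\gamma'}]$ is $T^{-1}$ times a sum of terms $\mathcal LY^{\gamma_1}Z^{\gamma_1'}$. Here, $\mathcal L$ has order at most two and uniformly smooth coefficients, and $2|\gamma_1|+|\gamma_1'|<2|\gamma|+|\gamma'|$. Duhamel's formula and induction on $2|\gamma|+|\gamma'|$ give
$$\|Y^\gamma Z^{\gamma'}e^{-itP}v_\xi\|_{H^j}\le C_{\gamma\gamma'j}\|v\|_2\quad\text{for }0\le t\le T.$$
So, for every $\ve>0$, the function $e^{-itP}v_\xi$ is concentrated within $h^{-\ve}\theta T$ of $2t\xi$ in space and within $h^{-\ve}\theta$ of $\xi$ in frequency. In particular, it agrees with the evolution on $\M$ up to $O(h^\infty)$. Only $O(h^{-n\ve})$ of the pieces meet a given ball in (i) or in (ii), and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:initial}]
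Fix $x$, $y$ and $z$, and condition on the bound for $\rho$ in \eqref{eq:sizes}. Write
$$H_0-z=P+W_1+W_2,\qquad W_1=2\nu^2\nabla\zeta\cdot\nabla\rho-\nu\Delta\rho-2e^{2\zeta}\rho.$$
Then $\|W_1\|_{\rm S}\le h^{k-1}$ and $\|W_2\|_{\rm S}\le h^{2k-1}$.

\emph{Step 1: a parametrix.} For $T>0$, define
$$m_T(P)=i\int_0^\infty\chi(t/T)e^{-itP}\,dt,\qquad\sigma_T(P)=-\frac1T\int_T^{2T}\chi'(t/T)e^{-itP}\,dt.$$
Then $Pm_T(P)=1-\sigma_T(P)$. With $T_1=L/\theta$ and $T_2=L/\theta^2$, put
$$\psi_1=m_{T_1}(P)J_x,\qquad\psi_2=-m_{T_2}(P)W_1\psi_1,\qquad\Phi=\sigma_{T_1}(P)J_x-\sigma_{T_2}(P)W_1\psi_1.$$
We have $\|\psi_1\|_2\le h^{-1}$, $\|\psi_2\|_2\le h^{k-3}$, and
$$(H_0-z)(\psi_1+\psi_2)=J_x-\Phi+O_{L^2}(h^{2k-4}).$$
Integrate this against $GJ_y$. By \eqref{eq:Ward}, $\|GJ_y\|_2^2\lesssim|K(y,y)|/s$. Since $k\ge10$, we obtain
\begin{equation}\label{eq:param}
K(x,y)=\int J_y\psi_1+\Xi+O\big(h+h|K(y,y)|^{1/2}\big),\qquad\Xi=\int\Phi\,GJ_y.
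\end{equation}

\emph{Step 2: the source $\Phi$ is spread out.} We have $\mathsf m(J_x)\lesssim\theta^{n/2}\le h^{50k}$, because $n\ge10^4k^2$. By Lemma \ref{lem:prop}, $\psi_1$ is concentrated within distance $O(T_1)$ of $x$, and $\mathsf m(\psi_1)\prec h^{49k}$.

Given $\omega$, the field $W_1$ is centred Gaussian. It is obtained from $\rho$ by a second order operator whose coefficients are uniformly smooth in the metric $\theta^2g_1$. So \eqref{eq:CM} shows that, for $v$ supported in the chart,
$$\Var\Big(\int W_1v\Big)\lesssim\int\varpi(\xi)|\widehat v(\xi)|^2\,d\xi,\qquad\varpi(\xi)=h^{2k}\theta^{-2\sigma}\langle\xi/\theta\rangle^{4-2\sigma}.$$
Here, $\int\varpi\lesssim(h/\theta)^{2k}\le1$. Applying this to modulations of $\psi_1$, we get
$$\E\Big(\|\widehat{W_1\psi_1}\|^2_{L^2(B(\xi,\theta))}\ \Big|\ \omega\Big)\lesssim\int\varpi(\xi')\|\widehat\psi_1\|^2_{L^2(B(\xi+\xi',\theta))}\,d\xi'\lesssim\mathsf m(\psi_1)^2.$$
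The Gaussian tail bound and a union bound give $\mathsf m((W_1\psi_1)^\flat)\prec h^{49k}$.

The function $\sigma_T$ decays rapidly at scale $1/T$. By Lemma \ref{lem:kernels} (v), we may therefore replace $J_x$ and $W_1\psi_1$ in $\Phi$ by $J_x^\flat$ and $(W_1\psi_1)^\flat$. The cells have diameter $O(\theta T_1)$, and $T_1=\theta T_2$. So Lemma \ref{lem:prop} (ii) gives
\begin{equation}\label{eq:spread}
\max_p\|\Phi\|_{L^2(C_p)}\prec h^{49k}.
\end{equation}

\emph{Step 3: averaging over one cell.} Write $\Xi=\sum_pY_p$ with $Y_p=\int_{C_p}\Phi\,GJ_y$. We claim that $\E_pY_p=O(h^\infty)$ unless $y\in B_{g_0}(x_p,4hL)$. The exception concerns a bounded number of cells.

Continue $\omega_p$ to the rectangle $|\Re\omega_p|\le\log(1/h)$, $0\le\Im\omega_p\le1$. The form of $b$ gives $|\nabla b_p|+|\Delta b_p|\le L^{-1/2}b_p+O(h^\infty)$. Hence both $W(\zeta)$ and $W(\zeta+\rho)$ satisfy
$$\Im W\le-\alpha b_p\Im\omega_p+O(h^\infty).$$
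Thus $\|G\|\lesssim1/s$, and $\|e^{-itP}\|\le2$ for $0\le t\le2T_2$. So $Y_p$ is holomorphic in $\omega_p$ and bounded by $h^{-C}$. We move the contour in $\E_p$ to $\Im\omega_p=1$. The vertical sides contribute $O(h^\infty)$ because of the Gaussian density.

On the top side, $\Im W\le-c\alpha$ in $B_{g_0}(x_p,2hL)$, and $v=GJ_y$ solves $(H_0-z)v=O(h^\infty)$ there. Take cutoffs $\chi_1,\chi_2$ in this ball that vary at scale $L$, with $\chi_2=1$ within distance $cL$ of the support of $\chi_1$. The imaginary part of $\langle(H_0-z)v,\chi_1^2v\rangle$ and the Caccioppoli inequality give
$$\alpha\|\chi_1v\|_2^2\lesssim L^{-1}\|\chi_2v\|_2^2+O(h^\infty).$$
Since $\alpha L=h^{-1/(2k)}$, iteration with nested cutoffs gives $\|v\|_{L^2(C_p)}=O(h^\infty)$. This proves the claim.

Resampling $\omega_p$ changes each of $H_0$, $P$ and $W_1$ by a potential that is bounded by $1$ and supported in $\operatorname{supp}b_p$. Therefore, for any $v$,
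$$\|(G^{(p)}-G)v\|_2\lesssim s^{-1}\|Gv\|_{L^2(\operatorname{supp}b_p)},\qquad\|(e^{-itP^{(p)}}-e^{-itP})v\|_2\le\int_0^t\|e^{-it'P}v\|_{L^2(\operatorname{supp}b_p)}\,dt'.$$
We expand $\Phi^{(p)}-\Phi$ as a telescoping sum in which the original operators act first. By bounded overlap,
$$\sum_p\|\Phi^{(p)}-\Phi\|_2^2\lesssim h^{-6},\qquad\sum_p\|(G^{(p)}-G)J_y\|_2^2\lesssim s^{-4}.$$
Together with \eqref{eq:spread}, which also holds for each $\Phi^{(p)}$, this verifies the hypotheses of Lemma \ref{lem:pairs} with $\kappa_1=h^{44k}$ and $\kappa_2=h^{-5k}$. Hence $\Xi\prec h^{19k}$.

\emph{Step 4: the main term.} For $\theta^{-2}\le t\le2T_1$, Lemma \ref{lem:prop} (ii) gives $\int J_y\,e^{-itP}J_x\prec h^{50k}$. For $t\le\theta^{-2}$, we compare with the Euclidean evolution by Duhamel's formula. Using \eqref{eq:coef}, Lemma \ref{lem:kernels} (iv) and the size of $W(\zeta)$, we get
$$\int J_y\,e^{-itP}J_x=E_t(d(x,y))+O(h^{3/4}).$$
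Integrating in $t$, we find $\int J_y\psi_1=E(d(x,y))+O(h^{2/3})$. Now \eqref{eq:param} with $x=y$ shows that $K(y,y)=O(1)$, and the proposition follows from \eqref{eq:param} for general $x$.
\end{proof}

\section{Proof of Theorem \ref{thm:sup}}\label{sec:flow}
In this section, we shrink the window almost to the mean spacing $1/N$. Fix a small $\ve_0>0$ and put
$$\eta_t=h^{-\ve_0}N^{-1}+\mu(s-t),\qquad\D_t=\big\{z:\eta_t/2\le\Im z\le4s+\eta_t,\ |\Re z-1|\le\Im z\big\}.$$
A \emph{characteristic} is a path $z_t=z_0-i\mu t$. If it lies in $\D_t$ at some time, then it does so at all earlier times. Proposition \ref{prop:initial} applies in a neighbourhood of $\D_0$.

Let $\Pi$ be the orthogonal projection onto the constants. With $\eta=\Im z$, define
$$Q^-=K\circ\overline K,\qquad Q^+=K\circ K,\qquad Z^-=\frac\eta\mu Q^--\Pi,\qquad Z^+=\frac\eta\mu Q^+.$$
We also put $f(x)=K(x,x)-E(0)$.

\begin{prop}[Local law]\label{prop:local}
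Uniformly for $0\le t\le s$ and $z\in\D_t$,
$$\Lambda\prec\ell+(N\eta)^{-1/2}\quad\text{and}\quad\|Z^\pm\|\prec\frac\eta s+\big(\ell+(N\eta)^{-1/2}\big)^{1/2}.$$
\end{prop}

We prepare the proof with three lemmas. In the first two, we assume that
\begin{equation}\label{eq:boot}
|z-1|\lesssim s,\qquad\|\varphi_t\|_{C^2}\le h^{4/5},\qquad\Lambda\le\delta,\quad\text{where }\ell\le\delta\le1.
\end{equation}

\begin{lemma}\label{lem:det}
Assume \eqref{eq:boot}.
\begin{enumerate}[(i).]
\item We have $\Psi=AK+R$ and $G=AKA^T+R_0(1+J)+O_{\rm S}(h^{4/5})$. Here, $A=1+O_{\rm S}(h^{4/5})$, and $R$ has bounded kernel and bounded Schur norm.
\item The kernels $\Psi$ and $K$, and each derivative of $K$, are bounded. Their rows and columns are $O(\eta^{-1/2})$ in $L^2$. The rows and columns of $\Psi-K$ are $O(h^{1/2}\eta^{-1/2})$ in $L^2$, and $\|\Psi_x\|_4\lesssim\|K_x\|_4+1$.
\item Both $K$ and $\Psi$ satisfy
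$$\|K_x\|_4^4\lesssim\delta^2/\eta,\qquad\|K\|_{4/3\to4}^2\lesssim\delta/\eta,\qquad\|K\|_{2\to4}^4\lesssim\delta/\eta^3.$$
\end{enumerate}
\end{lemma}
\begin{proof}
(i). Write $H_t-z=\Delta-1+W'$, so that $\|W'\|_{\rm S}\lesssim h^{4/5}$. Then $(1-J)G=R_0-R_0W'G$. That is, $G=A(JG+R_0)$ with $A=(1+R_0W')^{-1}$. Multiplying by $J$ gives the first formula, with $R=AR_0J$. Substituting $JG=\Psi^T$ gives the second.

(ii). The columns of $\Psi$, and hence of $K=J\Psi$, are controlled by \eqref{eq:Ward}. The other bounds follow from (i), from $K=K^T=\widetilde JK\widetilde J$, and from Minkowski's inequality.

(iii). The first bound follows from $|K|\le\delta+|E(d)|$, from $\int|E(d)|^4\lesssim1$ and from (ii). For the second, we argue as in the Tomas-Stein theorem and split the kernel at $d=h^{-1/n}$. The near part is bounded and has Schur norm $O(1/h)$. The far part is $O(\delta)$ and has norm $O(1/\eta)$ on $L^2$. We interpolate between $L^1\to L^\infty$ and $L^2\to L^2$, noting that $1/h\le\delta/\eta$. Finally, \eqref{eq:Ward} gives
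$$\|K\|_{2\to4}^2=\|K\|_{4/3\to2}^2\le\eta^{-1}\|\Im K\|_{4/3\to4}.$$
The bounds for $\Psi$ follow from (i).
\end{proof}

By (ii) and \eqref{eq:Ward}, we have the pointwise identity
\begin{equation}\label{eq:KK}
K^zK^{z'}=\frac{K^z-K^{z'}}{z-z'}+O(h^{1/2}/\eta).
\end{equation}
It holds whenever $z$ and $z'$, or their conjugates, satisfy \eqref{eq:boot} and have imaginary parts $\gtrsim\eta$. In particular, $\eta Q^-1=\mu+O(\delta)$, so
\begin{equation}\label{eq:ZPi}
\|Z^-\Pi\|\lesssim\delta.
\end{equation}

\begin{lemma}\label{lem:sde}
Along a characteristic, as long as \eqref{eq:boot} holds,
$$dK(x,y)=-\big(U_t^T(\Psi_x\Psi_y),d\BB_t\big)+\FF(x,y)\,dt,$$
where $(\cdot,\cdot)$ is the bilinear pairing and $\|U_t\|\le2$. Moreover, $U_t^T(\Psi_x\Psi_y)=K_xK_y+e_{xy}$, and
\begin{gather}
\|e_{xy}\|_2^2\lesssim\ell^2/\eta,\qquad\int\|e_{xy}\|_2^2\,dy\lesssim\ell^2/\eta^2,\label{eq:exy}\\
\FF(x,y)=\int fK_xK_y+O(\ell/\eta),\qquad\|\FF_x\|_2\lesssim\delta\eta^{-3/2},\qquad\|\FF_x\|_4\lesssim(\delta/\eta)^{5/4}.\label{eq:drift}
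\end{gather}
\end{lemma}
\begin{proof}
By It\^o's formula, $dW(\varphi_t)=U_t\,d\BB_t+(q+O(h^{1/2}))\,dt$, where
$$U_t=U+2(e^{2\varphi_t}-1)\mathcal N-2\nu^2\nabla\varphi_t\cdot\nabla\mathcal N.$$
By Lemma \ref{lem:kernels}, the kernels of $U_t-U$ and $U_tU_t^T-S$ are $O(h^{3/4}\langle d\rangle^{-\infty})$. Applying It\^o's formula to $G$, we obtain the stated equation with $\FF=\Psi^T\mathcal D\Psi$ and
$$\mathcal D=(U_tU_t^T)\circ G-q+\Sigma-i\mu+O(h^{1/2})=S\circ K-E(0)+O_{\rm S}(h^{1/2}).$$
The last step uses Lemma \ref{lem:det} (i) and the definition of $\Sigma$.

The kernel of $S$ is an approximate identity at scale $\ell$, and $K$ is Lipschitz. Hence $A^T\mathcal DA\widetilde J=f\widetilde J+O_{\rm S}(\ell)$. Since $\Psi=A\widetilde JK+R$, we get
$$\FF=K\big(f+O_{\rm S}(\ell)\big)K+\FF'.$$
Here, $\FF'$ collects the terms containing $R$. Its kernel is bounded and its columns are $O(\eta^{-1/2})$ in $L^2$. Now \eqref{eq:drift} follows from Lemma \ref{lem:det}. Finally,
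$$\|e_{xy}\|_2\lesssim\|\Psi_x\Psi_y-K_xK_y\|_2+h^{1/2}\|K_xK_y\|_2+\ell\|\nabla(K_xK_y)\|_2,$$
and \eqref{eq:exy} follows from Lemma \ref{lem:det} (ii).
\end{proof}

The next lemma gives a spectral gap at time zero. It takes the place of a dynamical assumption. The commutator in the proof is modelled on the hypocoercivity method for kinetic equations, see \cite{DMS}.

\begin{lemma}\label{lem:gap}
There is $c>0$ such that, with overwhelming probability, the Hermitian parts of $Z^\pm$ are at most $1-c$ for $t=0$ and $z\in\D_0$.
\end{lemma}
\begin{proof}
We work on the event of Proposition \ref{prop:initial}. Consider $Z^-$ first. By \eqref{eq:ZPi}, it is enough to treat a real function $v$ with $\int v=0$, $\|v\|_2=1$ and $\langle v,Z^-v\rangle\ge1/2$. We have
\begin{equation}\label{eq:Dirichlet}
\frac\eta{2\mu}\|[v,K]\|_{\HS}^2=1-\langle v,Z^-v\rangle+o(1),
\end{equation}
so we need a lower bound for the commutator.

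By Lemma \ref{lem:det} (ii), $\|(1+\Delta)Z^-\|_{\rm S}\lesssim1$. Hence $\langle v,(1+\Delta)^{-1}v\rangle\ge\|(1+\Delta)^{-1}v\|_2^2\gtrsim1$. Define the vector field $X=\nabla\Delta^{-1}(1+\Delta)^{-1}v$. The Poincar\'e inequality and the Bochner formula give
$$\Big|\int v\operatorname{div}X\Big|\gtrsim1,\qquad\|X\|_2\lesssim h^{-1},\qquad\|\nabla X\|_2+\|\nabla^*\nabla X\|_2\lesssim1.$$
We also regard $X$ as a first order operator. Since the curvature is $O(h^2)$ and $|\nabla W(\zeta)|\le h^{7/4}$,
$$\mathcal C:=[P,X]=-2\langle\nabla X,\nabla^2\rangle+X'\cdot\nabla,\quad\text{where }\|X'\|_2\lesssim1.$$
In particular, $\|\mathcal CK\|_{\HS}\lesssim\eta^{-1/2}$.

By \eqref{eq:KK}, the kernel of $\eta KK^*$ is $\mu\JJ(d)+o(1)$, and it has bounded third derivatives. By interpolation, its gradient and Hessian in the first variable are $o(1)$ and $-\frac\mu ng_1+o(1)$ on the diagonal. Therefore,
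\begin{equation}\label{eq:virial}
\eta\tr(K^*v\,\mathcal CK)=\frac{2\mu}n\int v\operatorname{div}X+o(1).
\end{equation}

On the other hand, $PK=J^2+\mathcal O\Psi$, where $\mathcal O=[W(\zeta),J]-J(W_1+W_2)$ satisfies $\|\mathcal O\|_{\rm S}+\|\nabla\mathcal O\|_{\rm S}\lesssim h^{7/4}$. So the rows and columns of $PK$ and $\nabla PK$ are $O(h^{7/4}\eta^{-1/2})$ in $L^2$. It follows that
$$|\tr(vK^*\mathcal CK)|\le\|PKv\|_{\HS}\|XK\|_{\HS}+\|Kv\|_{\HS}\|XPK\|_{\HS}\lesssim h^{3/4}/\eta.$$
Subtracting this from \eqref{eq:virial}, we get
$$1\lesssim\eta|\tr([K^*,v]\,\mathcal CK)|\lesssim\eta^{1/2}\|[v,K]\|_{\HS}.$$
By \eqref{eq:Dirichlet}, this proves the claim for $Z^-$.

For $Z^+$, note that $Q^--\Re Q^+=2\Im K\circ\Im K$ is positive semidefinite. This settles functions of mean zero. By \eqref{eq:KK}, Proposition \ref{prop:initial} and Cauchy's estimate,
$$Q^+1(x)=\partial_zK(x,x)+O(h^{1/2}/\eta)=O(h^{1/2}/\eta).$$
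So $Z^+\Pi$ and $\Pi Z^+$ are $o(1)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Fix a characteristic and a final time, at which its imaginary part is $\eta_{\rm f}$. For uniformity, it is enough to take a net of characteristics and dyadically spaced values of $\eta_{\rm f}$. For a small $\ve>0$, put
$$\delta=h^{-\ve}\big(\ell+(N\eta_{\rm f})^{-1/2}\big),\qquad\kappa=h^\ve\delta+\delta^{5/4}.$$
Then $\delta$ is at most a positive power of $h$. We stop the process when \eqref{eq:boot} first fails. It suffices to prove that $\Lambda\prec\kappa$, and the bound \eqref{eq:Z} below, up to the stopping time. Indeed, by continuity and \eqref{eq:sizes}, the process is then not stopped, with overwhelming probability. We write $\eta=\Im z_t$ and use that $\int dt/\eta\lesssim\log(1/h)$.

\emph{Step 1: a Riccati equation.} Let $Q=Q^\pm$ and $Z=Z^\pm$. By Lemma \ref{lem:sde}, the covariation term in $dQ$ is $(Q^2+O_{\rm S}(\ell/\eta^2))\,dt$, where $Q^2$ is the operator square. The terms containing $\FF$ are $O_{\rm S}(\delta/\eta^2)\,dt$.

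The martingale coefficients are sums of the symmetric kernels $A_i=\overline K\circ(\Psi^TV_i\Psi)$, or $A_i=K\circ(\Psi^TV_i\Psi)$, and their conjugates. Here, the functions $V_i$ are the images under $U_t$ of an orthonormal basis. These kernels act on a fixed space of dimension at most $(\operatorname{rank}J)^2\lesssim N^2$. In the first case, Lemma \ref{lem:det} gives
$$\sum_i\|A_iv\|_2^2\lesssim\int\big\|\Psi_x\cdot\Psi(\overline K_xv)\big\|_2^2\,dx\le\sup_x\|\Psi_x\|_4^2\ \|\Psi\|_{2\to4}^2\int\|K_xv\|_2^2\,dx\lesssim\frac\delta{\eta^3}\|v\|_2^2,$$
and the second case is the same. We apply Lemma \ref{lem:mart} up to each dyadic value of $\eta$ and obtain
$$Q_t=Q_0+\int_0^tQ^2\,dt'+\mathcal E_t,\qquad\|\mathcal E_t\|\prec\delta^{1/2}/\eta.$$

Put $\widetilde Z=Z-\eta\mathcal E/\mu$ and use the time $\tau=\log(\Im z_0/\eta)$. By \eqref{eq:ZPi} and $\|Z\|\lesssim1$,
$$\frac{d\widetilde Z}{d\tau}=-\widetilde Z+\widetilde Z^2+O_\prec(\delta^{1/2}).$$
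Without the error term, the solution is $e^{-\tau}Z_0\big(1-(1-e^{-\tau})Z_0\big)^{-1}$. By Lemma \ref{lem:gap}, its norm is $O(e^{-\tau})$. So Gronwall's inequality gives $\|\widetilde Z\|\le1/4$ at a bounded time $\tau$, after which the linear term dominates the quadratic one. We conclude that
\begin{equation}\label{eq:Z}
\|Z^\pm\|\le C\eta/s+O_\prec(\delta^{1/2}).
\end{equation}
In particular, for each fixed $a>0$, with overwhelming probability,
\begin{equation}\label{eq:Zint}
\int\|Z^\pm\|^a\,\frac{dt}\eta\lesssim1.
\end{equation}

\emph{Step 2: the $L^4$ norm.} Fix $x$ and let $I=\|K_x\|_4^4$. By Lemma \ref{lem:det}, $I\lesssim\delta^2/\eta$. The covariation term in $dI/dt$ is at most a constant times
$$\iint|K(x,y)|^2|\Psi(y',y)|^2|\Psi(y',x)|^2\,dy\,dy'\lesssim\frac{\|Z^-\|+h^{1/2}}\eta(I+1)+\frac1{N\eta^3}.$$
Here, we used $\Psi\circ\overline\Psi=\frac\mu\eta(\Pi+Z^-)+O_{\rm S}(h^{1/2}/\eta)$. The term containing $\FF$ is at most $4I^{3/4}\|\FF_x\|_4\lesssim\delta^{11/4}\eta^{-2}$. The quadratic variation of the martingale term grows at a rate
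$$\lesssim\|\Psi_x\|_4^2\,\|\Psi\|_{4/3\to4}^2\,I^{3/2}\lesssim\delta^5\eta^{-3}.$$
At $t=0$, we have $\eta I\lesssim\Lambda^2+\eta\lesssim h$. Since $d(\eta I)\le\eta\,dI$, Lemma \ref{lem:mart}, \eqref{eq:Zint} and Gronwall's inequality give
$$\eta I\prec h+\frac1{N\eta_{\rm f}}+\delta^{5/2}\lesssim\kappa^2.$$

\emph{Step 3: the entries.} The quadratic variation of $K(x,y)$ grows at a rate $\lesssim\|\Psi_x\|_4^2\|\Psi_y\|_4^2\prec\kappa^2/\eta$. By \eqref{eq:drift} and Proposition \ref{prop:initial}, uniformly in $x$ and $y$,
\begin{equation}\label{eq:entries}
K(x,y)-E(d(x,y))=\int_0^t\Big(\int fK_xK_y\Big)\,dt'+O_\prec(\kappa).
\end{equation}
On the diagonal, this reads $f=\int_0^tQ^+f\,dt'+O_\prec(\kappa)$.

Fix a large $p$. Interpolating between $L^2$ and $L^\infty$, we have $\|Q^+\|_{p\to p}\lesssim\|Z^+\|^{2/p}/\eta$. So \eqref{eq:Zint} and Gronwall's inequality give $\|f\|_p\prec N^{1/p}\kappa$. Since $\|K_xK_y\|_{p'}\lesssim1/\eta$, it follows from \eqref{eq:entries} that $\Lambda\prec N^{1/p}\kappa$. As $p$ is arbitrary, $\Lambda\prec\kappa$.
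\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sup}]
Let $u$ satisfy \eqref{eq:eig} and \eqref{eq:window}, and put $w=e^{\nu(\phi-\phi_1)}u$. By \eqref{eq:sizes} and \eqref{eq:conf},
$$\|w\|_2^2=N\big(1+O(h^{4/5})\big),\qquad(H_s-1)w=O(h^{n+1})\,w.$$
So, at $t=s$ and $z=1+i\eta_s$,
\begin{equation}\label{eq:quasi}
w=Gv,\quad\text{where }\|v\|_2\lesssim\eta_s\sqrt N.
\end{equation}
By Proposition \ref{prop:local} and \eqref{eq:Ward},
$$|Jw(x)|\le\|\Psi_x\|_2\|v\|_2\lesssim(N\eta_s)^{1/2}=h^{-\ve_0/2}.$$
Moreover, $(1-J)w=R_0(\Delta-1)w$ and $|(\Delta-1)w|\lesssim h^{4/5}|w|$. Using also $Jw=\widetilde JJw$, we get
\begin{equation}\label{eq:uw}
\|Jw\|_{C^1}\lesssim h^{-\ve_0/2},\qquad\|u-Jw\|_\infty\lesssim h^{4/5-\ve_0/2}.
\end{equation}

We now remove the conditioning. Consider the event that $\|\phi\|_{C^2(g_0)}\le A_0-1$ and that some eigenfunction in \eqref{eq:window} has $\|u\|_\infty>\lambda^{\ve_0}$. We have shown that its probability is $O(h^\infty)$. The windows \eqref{eq:window} with $h=j^{-1/(n+3)}$, $j=1,2,\dots$, cover all large $\lambda$. The Borel-Cantelli lemma, applied for countably many $A_0$ and $\ve_0$, completes the proof.
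\end{proof}

\section{Uniform equidistribution}\label{sec:uniform}
Proposition \ref{prop:local} describes averages over about $h^{-\ve_0}$ eigenfunctions. To isolate one of them, we need an error that is much smaller than $h^{\ve_0}$. In this section, we encode an observable as a tensor. Its norm is small at a time when the window still contains many more eigenvalues, and we show that the norm hardly grows afterwards.

\begin{prop}\label{prop:tensor}
Let $m\ge1$, $0<\ve_1\le1/(1000n)$ and $\ve_0=\ve_1/(10m)$. Let $\Theta$ be a real symmetric measure on $\M^m$ that depends only on $\phi_1$ and $h$ and has bounded total variation. Suppose that
\begin{equation}\label{eq:T1}
\sup_y\int\langle d(x_1,y)\rangle^{-1}\,d|\Theta|\lesssim h^{\ve_1}.
\end{equation}
If $m$ is even, suppose also that
\begin{equation}\label{eq:T2}
\Big|\int\prod_{i=1}^{m/2}\JJ(d(x_{2i-1},x_{2i}))\,d\Theta\Big|\lesssim h^{\ve_1}.
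\end{equation}
Then, with overwhelming probability, every $w$ as in \eqref{eq:quasi} satisfies
$$\Big|\int Jw(x_1)\cdots Jw(x_m)\,d\Theta\Big|\le h^{\ve_1/20}.$$
\end{prop}

\begin{proof}
Define $t_1$ by $N\eta_{t_1}=h^{-\ve_1}$. For $t_1\le t\le s$, write $\eta=\eta_t$ and $\delta=(N\eta)^{-1/2}$. Then $\ell\le h^{\ve_1/2}\le\delta\le h^{\ve_0/2}$. By Proposition \ref{prop:local}, $\Lambda\prec\delta$ throughout $\D_t$.

\emph{Step 1: a positive operator that dominates the resolvents.} Consider the characteristics $z^{(j)}=1+i(\eta+(2^j-1)\eta_s)$, for $j\ge0$ with $2^j\eta_s\le2s$. There are $O(\log(1/h))$ of them. Put
$$\mathsf F=\sum_j\Im G^{z^{(j)}},\qquad F=J\mathsf FJ,\qquad\mathsf f_x=\mathsf F^{1/2}J_x.$$
The functions $\mathsf f_x$ are real, and $(\mathsf f_x,\mathsf f_y)=F(x,y)\prec1$.

Let $z\in\D_t\cup\overline{\D_t}$, where the bar denotes conjugation. On the spectral subspace $|H_t-1|\le s$, we have $|G^z|\lesssim(|H_t-1|+\eta)^{-1}\lesssim\mathsf F$. On its complement, $|G^z|\lesssim1/s$. Hence there is a function $V^z$ of $H_t$, with $\|V^z\|\lesssim1$, such that the kernel
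$$\mathsf K^z(y,x)=(V^z\mathsf f_y,\mathsf f_x)$$
satisfies $\|K_x-\mathsf K_x\|_2+\|K_x-\mathsf K_x\|_\infty\lesssim1/s$. Since $\eta\le h^{n-1}$, this error is negligible. More precisely, we may replace $K_xK_y$ by $\mathsf K_x\mathsf K_y$ in Lemma \ref{lem:sde}, keeping the first estimates in \eqref{eq:exy} and \eqref{eq:drift}. We may also replace $K^zK^{z'}$ by $\mathsf K^z\mathsf K^{z'}$ in \eqref{eq:KK}.

By Lemma \ref{lem:det}, the pointwise powers $F^{\circ r}$ satisfy
\begin{equation}\label{eq:F}
\|F^{\circ r}\|\prec\frac1\eta\quad(r=1,2,3),\qquad\iint F^{\circ4}\prec\frac{N\delta^2}\eta=\frac1{\eta^2},\qquad\|F\|_{4/3\to4}^2\prec\frac\delta\eta.
\end{equation}
We also claim that
\begin{equation}\label{eq:Fgap}
\|(1-\Pi)F^{\circ2}(1-\Pi)\|\prec\delta^{1/10}/\eta.
\end{equation}
To see this, let $F'$ be the part of $F$ with $\Im z^{(j)}\le\delta^{-1/5}\eta$. The columns of $F-F'$ are $O_\prec(\delta^{1/10}\eta^{-1/2})$ in $L^2$. So $\|F^{\circ2}-F'^{\circ2}\|_{\rm S}\prec\delta^{1/10}/\eta$. As quadratic forms,
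$$0\le F'\le C\delta^{-1/5}\log(1/h)\Im K^{z^{(0)}}.$$
By the Schur product theorem, the corresponding inequality holds for the pointwise squares. Finally, $2(\Im K)^{\circ2}=Q^--\Re Q^+$ is $O_\prec(\delta^{1/2}/\eta)$ on functions of mean zero, by Proposition \ref{prop:local}. This proves \eqref{eq:Fgap}.

Let $\tau$ be an element of a tensor power of $L^2(\M)$. We write $\tau^{[r]}(y)$ for a contraction of $r$ of its factors with $r$ vectors of the form $V^z\mathsf f_y$, where $z$ may vary from factor to factor. The map $\mathcal T:\tau\mapsto(\mathsf f_y^{\otimes r},\tau)$ has $\mathcal T\mathcal T^*=F^{\circ r}$. So \eqref{eq:F} and \eqref{eq:Fgap} give the following bounds, with norms taken in the variable $y$:
\begin{gather}
\|\tau^{[r]}\|_2^2\prec\frac{\|\tau\|^2}\eta\quad(r\le3),\qquad\Big\|\int\tau^{[4]}\,dy\Big\|\prec\frac{\|\tau\|}\eta,\qquad\|\tau^{[1]}\|_4^4\prec\frac\delta\eta\|\tau\|^4,\label{eq:tau}\\
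\|\tau^{[2]}\|_2^2\prec\frac{\delta^{1/10}}\eta\|\tau\|^2+\frac1N\Big\|\int\tau^{[2]}\,dy\Big\|^2.\label{eq:taugap}
\end{gather}

\emph{Step 2: partial traces.} Call a kernel \emph{admissible} if it equals $K^z-K^{z'}$ with $z,z'\in\D_t\cup\overline{\D_t}$. For $0\le j\le m/2$ and admissible $\Gamma_1,\dots,\Gamma_j$, the tensor
$$\tau_j=\int\prod_{i=1}^j\Gamma_i(x_{2i-1},x_{2i})\ \mathsf f_{x_{2j+1}}\otimes\cdots\otimes\mathsf f_{x_m}\,d\Theta$$
is said to have \emph{level} $j$. Its squared norm is
\begin{equation}\label{eq:X}
\|\tau_j\|^2=\iint\prod_{i\le j}\Gamma_i(x_{2i-1},x_{2i})\overline{\Gamma_i}(x'_{2i-1},x'_{2i})\prod_{i>2j}F(x_i,x_i')\,d\Theta(x)\,d\Theta(x').
\end{equation}
We shall prove that, with overwhelming probability, all these tensors satisfy
\begin{equation}\label{eq:beta}
\|\tau_j\|^2\le\beta_j:=h^{\ve_1/4-j\ve_0/2}\quad\text{for }t_1\le t\le s.
\end{equation}

At time $t_1$, each kernel in \eqref{eq:X} equals $c\JJ(d)+O_\prec(h^{\ve_1/2})$ for a constant $c\prec1$. If $2j<m$, we apply \eqref{eq:T1} to one factor $F$. If $2j=m$, we apply \eqref{eq:T2}. In both cases, $\|\tau_j\|^2\prec h^{\ve_1/2}$ at time $t_1$. We stop the process when \eqref{eq:beta} first fails for some tensor.

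Before the stopping time, the last term of \eqref{eq:taugap} is controlled by the next level. Suppose that the two contractions in $\tau_j^{[2]}$ use parameters $z,z'$ from the $z^{(i)}$ and their conjugates. Then $\int\tau_j^{[2]}\,dy$ is obtained by inserting the kernel $\mathsf K^z\mathsf K^{z'}$ in the place of $\Gamma_{j+1}$, and we use \eqref{eq:KK}. If $z$ and $z'$ lie in opposite half-planes, then $|z-z'|\ge\eta$. Otherwise, the difference quotient is an average of $\partial_zK$ over a segment, and we apply Cauchy's formula on circles of radius $\eta/2$. In both cases, the quotient is an average of admissible kernels with coefficients $O(1/\eta)$. Hence $\|\int\tau_j^{[2]}\,dy\|^2\prec\beta_{j+1}/\eta^2$, and
\begin{equation}\label{eq:FF}
\|\tau_j^{[2]}\|_2^2\prec\big(\delta^{1/10}\beta_j+\delta^2\beta_{j+1}\big)/\eta.
\end{equation}

\emph{Step 3: It\^o's formula.} Let all the spectral parameters move along characteristics or their conjugates, for as long as they remain admissible. Each factor in \eqref{eq:X} is a combination of $O(\log(1/h))$ kernels $K^z$, and we apply Lemma \ref{lem:sde} to each. Since $\Theta$ has bounded variation and all the factors are $O_\prec(1)$, the errors in that lemma contribute $O_\prec(\ell)$ in total.

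In the main terms, a differentiated factor $K(x,x')$ is replaced by $\mathsf K(y,x)\mathsf K(y,x')$. For a factor $F$, this contracts one slot of each copy of $\tau_j$ at $y$. For a factor $\Gamma$, it replaces one copy of $\tau_j$ by some $\tau_{j-1}^{[2]}(y)$. In the drift, the result is integrated against $f(y)$, where $\|f\|_\infty\prec\delta$ and $\|f\|_2\prec\eta^{-1/2}$. In a covariation, two factors are replaced at the same point $y$, and $y$ is integrated out. By \eqref{eq:tau} and \eqref{eq:FF}, the coefficients of $dt$ are bounded as follows, up to conjugation:
$$\begin{array}{lll}
\text{drift of }F:&\|f\|_\infty\|\tau_j^{[1]}\|_2^2&\prec\delta\beta_j/\eta,\\[3pt]
\text{drift of }\Gamma:&\|f\|_2\,\|\tau_{j-1}^{[2]}\|_2\,\|\tau_j\|&\prec(\beta_{j-1}\beta_j)^{1/2}/\eta,\\[3pt]
\text{covariation of }F\text{ and }F:&\|\tau_j^{[2]}\|_2^2&\prec(\delta^{1/10}\beta_j+\delta^2\beta_{j+1})/\eta,\\[3pt]
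\text{covariation of }F\text{ and }\Gamma:&\|\tau_{j-1}^{[3]}\|_2\,\|\tau_j^{[1]}\|_2&\prec(\beta_{j-1}\beta_j)^{1/2}/\eta,\\[3pt]
\text{covariation of }\Gamma\text{ and }\overline\Gamma:&\|\tau_{j-1}^{[2]}\|_2^2&\prec\beta_{j-1}/\eta,\\[3pt]
\text{covariation of }\Gamma\text{ and }\Gamma:&\|\int\tau_{j-2}^{[4]}\,dy\|\,\|\tau_j\|&\prec(\beta_{j-2}\beta_j)^{1/2}/\eta.
\end{array}$$
Similarly, the quadratic variation of the martingale term grows at a rate
$$\prec\|\tau_j^{[1]}\|_4^4+\|\tau_{j-1}^{[2]}\|_2^2\,\|\tau_j\|^2\prec(\delta\beta_j^2+\beta_{j-1}\beta_j)/\eta.$$
Terms that refer to a level outside $[0,m/2]$ do not occur.

Now $\delta^2\le h^{\ve_0}$ and $\beta_{j-1}=h^{\ve_0/2}\beta_j$. Integrating in time and using Lemma \ref{lem:mart}, we get
$$\|\tau_j\|^2\prec h^{\ve_1/2}+\ell+h^{\ve_0/20}\beta_j\lesssim h^{\ve_0/20}\beta_j$$
up to the stopping time, uniformly over the characteristics. So, with overwhelming probability, the process is not stopped. This proves \eqref{eq:beta}.

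\emph{Step 4: conclusion.} At $t=s$ and $z=1+i\eta_s$, we have $|G|^2\le\mathsf F/\eta_s$. So \eqref{eq:quasi} gives $w=\mathsf F^{1/2}v'$ with $\|v'\|_2\lesssim h^{-\ve_0/2}$. That is, $Jw(x)=(\mathsf f_x,v')$. Therefore,
$$\Big|\int Jw(x_1)\cdots Jw(x_m)\,d\Theta\Big|\le\|\tau_0\|\,\|v'\|_2^m\lesssim h^{\ve_1/8-\ve_1/20},$$
which is smaller than $h^{\ve_1/20}$.
\end{proof}

We now choose the measure $\Theta$ that describes a moment on a small ball.

\begin{proof}[Proof of Theorems \ref{thm:sse} and \ref{thm:mom}]
Take $\ve_1=\min\{\ve,1/(1000n)\}$ and $\ve_0=\ve_1/(10m)$. Let $B$ be a $g_1$-ball of radius at least $h^{-\ve}/2$. Fix $y_1,\dots,y_m$ and put $c_m=\E(\mathsf u(y_1)\cdots\mathsf u(y_m))$.

Let $\Theta_1$ be the symmetrised law of $(\exp_xy_1,\dots,\exp_xy_m)$, where $x$ is uniform in $B$. Here, the exponential map and the normalisation of the frame are those of $g_1$. If $m$ is odd, then $c_m=0$ and we put $\Theta=\Theta_1$. If $m$ is even, we put $\Theta=\Theta_1-c_m\Theta_2$, where $\Theta_2$ is the symmetrised law of $(x_1,x_1,\dots,x_{m/2},x_{m/2})$ for independent uniform points $x_i\in\M$.

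Condition \eqref{eq:T1} follows from the volume growth of balls. To check \eqref{eq:T2}, note that symmetrisation averages over the $(m-1)!!$ pairings. Since $d(\exp_xy_i,\exp_xy_j)=|y_i-y_j|+O(h)$, Wick's formula shows that the integral against $\Theta_1$ is $c_m/(m-1)!!+O(h)$. The integral against $\Theta_2$ is $1/(m-1)!!+O(h)$, because every pairing but one joins two independent points. So \eqref{eq:T2} holds.

Let $u$ satisfy \eqref{eq:eig} and \eqref{eq:window}, and let $w$ be as in the proof of Theorem \ref{thm:sup}. By \eqref{eq:uw}, the integral of $Jw(x_1)\cdots Jw(x_m)$ against $\Theta_2$ is $1+O(h^{1/2})$. Proposition \ref{prop:tensor} therefore gives
\begin{equation}\label{eq:final}
\frac1{\Vol(B)}\int_B\prod_{i=1}^mJw(\exp_xy_i)\,dx=c_m+O(h^{\ve_1/20}).
\end{equation}
With overwhelming probability, this holds for all such $u$, and for a net of mesh $h$ of centres, radii and points $y_i$.

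By \eqref{eq:sizes}, $\lambda^2g=e^{2\varphi}g_1$ with $\|\varphi\|_{C^2}\lesssim h^{4/5}$. So distances and volumes in these two metrics agree up to a factor $1+O(h^{4/5})$, and their exponential maps agree on bounded vectors up to $O(h^{4/5})$. By the Bishop-Gromov inequality, changing a radius by such a factor changes a ball by a set of relative volume $O(h^{4/5})$. In view of \eqref{eq:uw}, we may thus pass in \eqref{eq:final} from the net to all parameters, from $g_1$ to $\lambda^2g$, and from $Jw$ to $u$, at a cost $O(h^{1/2})$.

The Borel-Cantelli argument in the proof of Theorem \ref{thm:sup} now gives Theorem \ref{thm:mom} with $c=\ve_1/30$. Theorem \ref{thm:sse} is a special case.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i). Gaussian laws are determined by their moments, so Theorem \ref{thm:mom} gives convergence of the finite dimensional distributions. By Theorem \ref{thm:sse}, the local $L^2$ norms of $u_x$ are bounded in mean square over $x$. Interior elliptic estimates then give tightness.

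(ii). This follows from (i) and the boundedness of all even moments.

(iii). Let $\mathsf M$ be a semiclassical measure of the sequence. It is a probability measure on $S^*\M$, because no mass escapes to infinity in frequency. We apply Theorem \ref{thm:mom} to finitely many frame fields, chosen so that one of them is smooth near any given point. For a continuous function $a$ supported where the frame is smooth, and for every $y\in\R^n$,
$$\int a(x)e^{i\langle\xi,y\rangle}\,d\mathsf M(x,\xi)=\lim\frac1{\Vol(\M)}\int_\M a(x)u_x(0)u_x(y)\,d\Vol=\frac{\JJ(|y|)}{\Vol(\M)}\int_\M a\,d\Vol,$$
with volumes taken in $g$. By uniqueness of the Fourier transform in $\xi$, $\mathsf M$ is the Liouville measure.
\end{proof}

\end{document}
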